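\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[square,authoryear]{natbib}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\cP}{\mathcal P}
\newcommand{\cL}{\mathcal L}
\newcommand{\cR}{\mathcal R}
\newcommand{\cO}{\mathcal O}
\newcommand{\cY}{\mathcal Y}
\newcommand{\sg}{\mathsf g}
\newcommand{\sq}{\mathsf q}
\newcommand{\sW}{\mathsf W}
\newcommand{\sx}{\mathsf x}
\newcommand{\sz}{\mathsf z}
\newcommand{\sa}{\mathsf a}
\newcommand{\pf}{\noindent\textbf{Proof.} }
\newcommand{\epf}{$\qquad\blacksquare$\medskip}

\begin{document}

\title{Finite-time blow-up for planar Euler-Yang-Mills fluids}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent\textbf{AMS Classification:} 35Q35, 35B44, 70S15, 37K65, 76W05

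\noindent\textbf{Keywords:} Euler-Yang-Mills equations, chromohydrodynamics, blow-up, global regularity, adjoint orbit, Jacobi equation

\begin{abstract}
The global regularity problem for an ideal incompressible gauge-charged fluid on the flat two-torus is solved. For every compact structure group of positive dimension there are smooth initial data whose solution becomes singular in finite time, with no boundary and no external force. The Yang-Mills field and its first derivatives remain bounded. If the charges of all particles lie in one adjoint orbit, then every smooth solution is global precisely when this orbit is a point. The singularity is built from pairs of nearly parallel waves, each obtained from a two-point boundary value problem for the flow.
\end{abstract}

\section{Introduction}

Since the work of \cite{Arnold}, the Euler equations
\begin{equation}\label{Euler}
\partial_tv+v\cdot\nabla v+\nabla p=0,\qquad\operatorname{div}v=0
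\end{equation}
for an \textbf{ideal incompressible fluid} have been read as geodesic equations on the group of volume-preserving diffeomorphisms. \cite{EM} based a local existence theory on this reading. In two dimensions, smooth solutions of \eqref{Euler} exist for all time (\cite{Wolibner}), and so do smooth solutions of the source-free \textbf{Yang-Mills equations} (\cite{GV}).

The two systems are coupled in the \textbf{Euler-Yang-Mills equations} of \cite{GHK}. \cite{GBR} extended Arnold's picture to them, with the automorphism group of a principal bundle in the role of the diffeomorphism group. Let $G$ be a compact Lie group and $\gamma$ an invariant inner product on its Lie algebra $\mathfrak g$. For the trivial bundle over the flat torus $\mathbb T^2=\mathbb R^2/\mathbb Z^2$, the incompressible homogeneous equations are
\begin{equation}\label{EYM}
\left\{\begin{array}{l}
\partial_tv_i+v\cdot\nabla v_i+\partial_ip=\gamma(Q,F_{i\mu}v^\mu),\qquad\operatorname{div}v=0,\\[4pt]
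v^\mu D_\mu Q=0,\\[4pt]
D_0E_i=D_lF_{il}-Qv_i,\qquad D_iE_i=Q-\mathbf N.
\end{array}\right.
\end{equation}
Here $Q$ is the $\mathfrak g$-valued charge, $v^0=1$, $D_\mu=\partial_\mu+[A_\mu,\cdot\,]$, $F$ is the curvature of the connection $A$, and $E_i=F_{i0}$. The constant central element $\mathbf N$ is a neutralizing background. The Gauss law forces it to be the central part of the mean charge, so it vanishes when $G$ is semisimple.

We ask whether the coupling preserves global regularity, and show that it does not. \textit{For every $G$ of positive dimension, \eqref{EYM} has smooth solutions with $\mathbf N=0$ that blow up in finite time, while $v$, $F$ and $DF$ stay bounded} (Theorem \ref{main}). The case $G=S^1$ is the incompressible Euler-Maxwell system with variable charge. A fluid made of \textbf{one species of particles} has its charge in a single adjoint orbit. For connected $G$, we prove that \textit{all smooth solutions for such a fluid are global if and only if the orbit is a point} (Theorem \ref{dichotomy}). Thus a planar fluid of identical electric charges stays smooth, whereas a planar fluid of identical $\operatorname{SU}(2)$ or $\operatorname{SU}(3)$ charges need not.

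The proof belongs to the multiscale program begun by \cite{CMZ} and continued, with smooth forcing, by \cite{AB}. Blow-up from smooth data for the unforced three-dimensional Euler equations was obtained by \cite{OpenAI}; see also \cite{ABC}. We take three ideas from that work: each new wave is selected by a two-point problem in time, this problem is coercive under an upper bound for the pressure Hessian (a condition that goes back to \cite{Brenier}), and a sawtooth profile preserves the bound. The method has since been applied to the porous media equation by \cite{Zheng} and \cite{Dai}. Closest to our work are the unforced blow-up theorems of \cite{CHX} for the Boussinesq equations and of \cite{SWZ} for the axisymmetric Euler equations. The latter paper also describes the former and announces a version on $\mathbb R^2$. We use their accelerating inclined shear as our starting configuration. Like \cite{SWZ}, we correct approximate solutions through a Lagrangian endpoint problem.

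These theorems do not cover \eqref{EYM}. In them a conserved scalar is pulled by a prescribed force field. In \eqref{EYM} the charge rotates along trajectories, and the force field solves a nonlinear wave equation driven by the fluid. Every new wave therefore changes the force on all earlier ones. We control this feedback by two observations. The field is one derivative smoother than its source when the fluid is slower than light, and the feedback is small in the action if the time scales shrink fast enough. To obtain such time scales we use a two-wave mechanism. A first wave creates a strong shear almost orthogonal to the force. A second wave is turned over by this shear, as in \cite{Orr}, and then cancels it. What remains is a steep unstable charge gradient, whose tilt is a power greater than one of the previous tilt. The gain is large enough that Sobolev estimates and expansions of finite order suffice.

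We proceed as follows. In \S\ref{sec:conv} the gauge is fixed and the equations are written in terms of the flow. The fields are estimated in \S\ref{sec:fields}, and the two-point problem for the particles is solved in \S\ref{sec:particles}. In \S\ref{sec:waves} one wave is added to a given solution. The effect of a pair of waves is computed in \S\ref{sec:pair}. Finally, \S\ref{sec:blowup} contains the iteration and the two main theorems.

\section{Gauge, flow, and norms}\label{sec:conv}

\subsection{The Lorenz gauge}
Raise indices with the metric $(-,+,+)$. The field equations in \eqref{EYM} say that $D^\mu F_{\mu\nu}=\mathcal J_\nu$, where $\mathcal J=(Q-\mathbf N,-Qv)$. The fluid equations give $D^\nu\mathcal J_\nu=0$. We solve instead the semilinear wave equations
\[
D^\mu F_{\mu\nu}+D_\nu(\partial^\mu A_\mu)=\mathcal J_\nu,
\]
with $A_0=0$, $\partial_tA_0=\partial_iA_i$ and $\partial_tA_i=-E_i$ at $t=0$. Then $\partial^\mu A_\mu$ solves the homogeneous covariant wave equation. Its Cauchy data vanish if the Gauss law holds initially, and in that case we recover \eqref{EYM}. Note that this constraint does not involve the initial velocity.

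Let $\cL_0=\left(\begin{smallmatrix}\partial_2&\partial_1\\ \partial_1&-\partial_2\end{smallmatrix}\right)$, so that $\cL_0^2=\Delta$. Collect the matrices $A_\nu\mathrm I$ and $(\partial_t+\cL_0)(A_\nu\mathrm I)$ in one unknown $W$. Then $A$ and its first derivatives are linear functions of $W$, and the wave equations are equivalent to
\begin{equation}\label{W}
\partial_tW=\cL W+\mathcal N(W)+j(Q,v).
\end{equation}
Here $\mathcal N$ and $j$ are polynomials, and $\cL=\cL^1\partial_1+\cL^2\partial_2$ has a constant symmetric symbol with $\cL(\zeta)^2=|\zeta|^2$.

The unknowns $(v,Q,W)$ are coupled only through transport and terms of order zero. The usual energy method therefore gives a unique maximal smooth solution, depending continuously on the data in $C^\infty$.

\subsection{The flow}
Fix smooth data $(Q_0,W_0)$. Let $X(t,y)$, $0\le t\le T$, be a path of diffeomorphisms of $\mathbb T^2$ with $X(0)=\mathrm{id}$. Write $\partial X$ for its Jacobian matrix, $J=\det\partial X$, and $v=\dot X\circ X^{-1}$. A dot on an Eulerian quantity denotes $\partial_t+v\cdot\nabla$. The path determines $q=Q\circ X$ and $W$ through \eqref{W} and
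\begin{equation}\label{q}
\dot q=-[A_\mu v^\mu,q]=:f_*(q,\dot X,W\circ X).
\end{equation}
In particular $|q|=|Q_0|$. The force $\gamma(q,F_{i\mu}v^\mu)$ is a polynomial $f(q,\dot X,W\circ X)$, and we denote its value on the path by $f[X]$. Put
\[
w=\ddot X-f[X],\qquad\Pi=-(\partial w\,\partial X^{-1})^T,\qquad\Phi(X)=\bigl(\mathbb P(\partial X^Tw),\,J-1\bigr),
\]
where $\mathbb P$ is the Leray projection in $y$. We call $X$ a \textbf{solution} if $\Phi(X)=0$. It is then the flow of a solution of \eqref{EYM}, and $\Pi=\nabla^2p\circ X$.

\subsection{Norms and admissible paths}
Let $\|\cdot\|_m$ be the norm of $L^\infty_tH^m$, and let $[\xi]_m=\|\xi\|_m+\|\dot\xi\|_m+\|\ddot\xi\|_m$. Denote by $\mathcal X^m$ the space of $\xi$ with $[\xi]_m<\infty$ that vanish at $t=0$ and $t=T$. The space $\cY^m$ consists of pairs whose first entry is a divergence free field in $L^\infty_tH^m$, and whose second entry is a function in $W^{2,\infty}_tH^{m-1}$ with zero mean that vanishes at $t=0,T$. Set
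\[
\langle X\rangle_m=2+T^{-1}+[X-\mathrm{id}]_m+\|(Q_0,W_0)\|_{H^{m+2}}.
\]
The symbol $\cP_m$ stands for a bound of the form $\langle X\rangle_m^{C_m}$.

For $m\ge4$ and $\frac12\le J\le2$, composition with $X$ and $X^{-1}$ is bounded by $\cP_m$ on $H^k$, $k\le m$. We also use the identity $\mathbb P(\partial U^TU')=-\mathbb P(\partial U'^{\,T}U)$. This bilinear expression has a curl that is a sum of Jacobians, so it maps $H^m\times H^m$ into $H^m$ with the usual tame bound.

\begin{definition}
A path is \textbf{admissible} with constants $(K,\delta_0)$ if $T\le\delta_0$,
\[
|q|+|\ddot X|+|W\circ X|+|\nabla W\circ X|\le K,\qquad|\dot X|+|J-1|+|\dot J|\le\delta_0,
\]
and there are nonnegative functions $\kappa_1(t),\kappa_2(t)$ such that $\Pi\le\kappa_1$ as a quadratic form, $|\nabla v|+|DQ|\le\kappa_2$, and
\begin{equation}\label{cost}
\int_0^T\bigl((T-t)\kappa_1+(T-t)^2\kappa_2\bigr)dt\le\delta_0.
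\end{equation}
\end{definition}

Admissibility persists when $T$ is decreased. The number $K$ will be fixed in \S\ref{sec:initial}, and $\delta_0$ is small depending on $K$. The constants $C$, $c$, and those implied by $O$, $\lesssim$ and $\asymp$, may depend on $K$.

\section{Estimates for the fields}\label{sec:fields}

The next lemma is a form of the nonresonant smoothing used for the Vlasov-Maxwell system by \cite{BGP}.

\begin{lemma}\label{gain}
Let $m\ge4$, $|v|\le\frac12$ and $\frac12\le J\le2$. If $\partial_tU=\cL U+j$ and $U(0)=0$, then
\[
\|U\|_{k+1}\le\cP_m\bigl(\|j\|_k+\|\partial_tj+v\cdot\nabla j\|_k\bigr),\qquad0\le k\le m.
\]
\end{lemma}
\pf Since $[\partial^k,v\cdot\nabla]$ maps $H^k$ to $L^2$ with norm at most $\cP_m$, it suffices to treat $k=0$. We may assume that $v$ and $j$ are smooth. Put $\mathcal M=\cL+v\cdot\nabla$ and $M=1+\sup|\operatorname{div}v|$. The operator $M-\mathcal M$ is coercive on $L^2$. Moreover
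\[
\|\cL U\|_{L^2}=\|\nabla U\|_{L^2},\qquad\|v\cdot\nabla U\|_{L^2}\le\tfrac12\|\nabla U\|_{L^2}.
\]
By the method of continuity, $M-\mathcal M:H^1\to L^2$ is invertible, with inverse bounded by $\cP_m$.

Let $U_1=(M-\mathcal M)^{-1}j$. The commutator of $\mathcal M$ with $\partial_t+v\cdot\nabla$ is a first order spatial operator whose coefficients involve only $v$, $\nabla v$ and $\dot v$. Hence both $U_1$ and $\dot U_1$ satisfy the asserted $H^1$ bound. Now $(\partial_t-\cL)(U-U_1)=MU_1-\dot U_1$, and the $H^1$ energy estimate finishes the proof.\epf

A variation $\xi$ of the path induces variations $\delta q,\delta W$, with zero initial values, that solve
\begin{equation}\label{var}
\begin{aligned}
\delta\dot q&=f_*'\cdot\bigl(\delta q,\ \dot\xi,\ \delta W\circ X+(\nabla W\circ X)\xi\bigr),\\
\partial_t\delta W&=\cL\,\delta W+\mathcal N'(W)\delta W+\bigl(j'\cdot(\delta q,\dot\xi)-(\nabla j\circ X)\xi\bigr)\circ X^{-1}.
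\end{aligned}
\end{equation}
We split the variation of the force as $f_0\xi+f_1\xi$. The \textbf{frozen part} $f_0\xi$ is obtained by setting $\delta W=0$, and it acts on each particle separately.

\begin{lemma}\label{fields}
Let $m\ge4$, $|\dot X|\le\frac12$ and $\frac12\le J\le2$. As long as $|W|\le K+1$:
\begin{itemize}
\item[\bf i] $\|q\|_m+\|W\|_{m+1}\le\cP_m$;
\item[\bf ii] $\|\delta q\|_k+\|\delta W\|_{k+1}+\|f_1\xi\|_{k+1}\le\cP_m[\xi]_k$ for $0\le k\le m-1$;
\item[\bf iii] if $m\ge7$, the second variation of $f[X]$ is bounded in $\|\cdot\|_4$ by $\cP_m[\xi]_4[\xi']_4$.
\end{itemize}
If $X$ is admissible, then also
\begin{equation}\label{L2}
\|\delta q(t)\|_{L^2}+\|\delta W(t)\|_{L^2}\le C\int_0^t\bigl(\|\dot\xi\|_{L^2}+(1+\kappa_2)\|\xi\|_{L^2}\bigr)dt'.
\end{equation}
\end{lemma}
\pf We argue by induction on the number of derivatives, starting from the $L^2$ energy estimate. Suppose that $W$ is bounded in $H^k$, with $k\le m$. Equation \eqref{q} and Moser's inequality bound $q$ and $\dot q$ in $H^k$. This bounds $j$ and its material derivative in $H^k$. By Lemma \ref{gain}, the contribution of $j$ to $W$ is bounded in $H^{k+1}$. Since $\|\mathcal N(W)\|_{H^{k+1}}\le C_k(1+\|W\|_{H^{k+1}})$, Gronwall's inequality bounds $W$ in $H^{k+1}$. The exponents in Gronwall's inequality depend only on $K$ and $k$, so all bounds are polynomial. This proves \textbf{i}.

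The same induction applies to \eqref{var}. The coefficients of the highest derivatives of $\delta q$ and $\delta W$ are bounded by $C$, and commutators contain fewer derivatives of these unknowns. The restriction $k\le m-1$ comes from the factor $\nabla j$. Finally, $\|f_1\xi\|_{k+1}\le\cP_m\|\delta W\|_{k+1}$. This proves \textbf{ii}.

In the second variation of the source in \eqref{W}, at most one derivative falls on $\xi$, $\xi'$ or a first variation. This source and its material derivative are therefore bounded in $H^3$, and the second variation of $W$ is bounded in $H^4$. The term $(\nabla\delta W\circ X)\xi'$ is bounded in $H^4$ by \textbf{ii}. This gives \textbf{iii}. Inequality \eqref{L2} is the $L^2$ estimate for \eqref{var}, since $|\nabla j|\le C(1+\kappa_2)$.\epf

We shall use the following \textbf{stability property}. Suppose that $(q^\circ,W^\circ)$ is bounded by $K$, has polynomially bounded Sobolev norms, and satisfies \eqref{W}, \eqref{q} and the initial conditions up to an error $\varrho$ in $L^2$. While $|W|\le K+1$, the $L^2$ distance from $(q^\circ,W^\circ)$ to $(q,W)$ is at most $C\varrho$. By \textbf{i} and interpolation, the distance in higher norms is at most a polynomial bound times a positive power of $\varrho$. If $\varrho$ is smaller than the inverse of a suitable polynomial bound, a continuity argument shows that $(q,W)$ exists on $[0,T]$ and satisfies these estimates.

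\section{The two-point problem for the particles}\label{sec:particles}

\subsection{The linearized problem}
By the Piola identity, the derivative of $\Phi$ at $X$ is
\[
L\xi=\Bigl(\mathbb P\,\partial X^T(\ddot\xi+\Pi\xi-f_0\xi-f_1\xi),\ \operatorname{div}(J\,\partial X^{-1}\xi)\Bigr).
\]
Let $L_0$ be the same operator without $f_1$.

\begin{proposition}\label{linear}
Let $X$ be admissible, $m\ge4$ and $0\le k\le m$. Then $L$ and $L_0$ are isomorphisms from $\mathcal X^k$ to $\cY^k$, and their inverses are bounded by $\cP_m$.
\end{proposition}
\pf Let $k=0$. Write the second datum as $\operatorname{div}\eta_0$, with $\eta_0\in\mathcal X^0$, and put
\[
\xi=J^{-1}\partial X(\eta_0+\eta),\qquad\operatorname{div}\eta=0.
\]
We test the first equation against divergence free fields in $H^1_0([0,T];L^2)$. On the corresponding fields $\xi=J^{-1}\partial X\eta$, the quadratic form is
\[
\iint\bigl(J|\dot\xi|^2+\dot J\,\dot\xi\cdot\xi-J\,\xi\cdot\Pi\xi+J\,\xi\cdot(f_0+f_1)\xi\bigr)\,dy\,dt.
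\]
Let $\mathcal I=\iint|\dot\xi|^2$. Since $\xi(T)=0$, we have $\|\xi(t)\|_{L^2}^2\le(T-t)\mathcal I$. The third term is thus at least $-2\mathcal I\int(T-t)\kappa_1$. By \eqref{L2}, the fourth is bounded in absolute value by
\[
C\mathcal I\Bigl(T+\int_0^T(T-t)^2\kappa_2\,dt\Bigr).
\]
Hence the form is at least $\mathcal I/2$ if $\delta_0$ is small. The Lax-Milgram theorem gives a unique weak solution. The coefficient of $\ddot\eta$ in the equation is $\mathbb PJ^{-1}\partial X^T\partial X\,\mathbb P$, which is positive definite with inverse bounded by $\cP_m$. So the equation bounds $\ddot\eta$, first in $L^2_tL^2$ and then in $L^\infty_tL^2$. The same argument applies to $L_0$.

Now suppose that the estimate holds for $k-1$, and apply $k$ derivatives in $y$. Then $\partial^k\xi$ solves the problem for $L_0$, with additional data coming from $f_1\xi$ and from commutators. We claim that these are bounded in $\cY^0$ by $\cP_m[\xi]_{k-1}$.

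For $f_1\xi$ this is Lemma \ref{fields}\,\textbf{ii}. The commutators are products in $H^{a}\cdot H^{b}\subset L^2$, with $a,b\ge0$ and $a+b\ge m-2$, except when $k=m$ and all derivatives fall on $\partial X$ or $\partial w$. In that case one derivative is moved to the other factor, using the identity for $\mathbb P$ in \S\ref{sec:conv} or the symmetry of the polarized determinant. The other factor is then bounded by $\cP_m[\xi]_3$. The new second datum still vanishes at $t=0,T$ because $\xi$ does. This proves the claim. Replacing one derivative by a difference quotient justifies the computation.\epf

\subsection{Exact solutions}

\begin{proposition}\label{exact}
\begin{itemize}
\item[\bf i] For $m\ge7$ there is a bound $\cP=\cP_{m+2}$ with the following property. Let $X$ be smooth and admissible, with $J(T)=1$. If $\varrho\le\cP^{-1}$ and $\|\Phi(X)\|_{\cY^m}\le\varrho\cP^{-1}$, then there is exactly one $\xi\in\mathcal X^m$ with $[\xi]_m\le1$, $[\xi]_4\le\varrho$ and $\Phi(X+\xi)=0$.
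\item[\bf ii] An admissible solution with $\langle X\rangle_4<\infty$ and smooth $X(T)$ is smooth. For every $m\ge4$,
\[
\langle X\rangle_m\le\bigl(\langle X\rangle_4+\|X(T)-\mathrm{id}\|_{H^m}+\|(Q_0,W_0)\|_{H^{m+2}}\bigr)^{C_m}.
\]
\end{itemize}
\end{proposition}
\pf \textbf{i}. The set $\{[\xi]_m\le1,\ [\xi]_4\le\varrho\}$ is complete for $[\cdot]_4$. By the stability property, $\Phi(X+\xi)$ is defined on it. Let
\[
\mathcal Q(\xi)=\Phi(X+\xi)-\Phi(X)-L\xi.
\]
Lemma \ref{fields}\,\textbf{iii} gives $\|\mathcal Q(\xi)-\mathcal Q(\xi')\|_{\cY^4}\le\cP_m\varrho\,[\xi-\xi']_4$.

Next we estimate $\mathcal Q$ in the top norm. If $W$ is frozen at its value for $X$, Moser's inequality bounds the remainder in $\cY^m$ by $\cP_{m+2}[\xi]_m[\xi]_4$. By Lemma \ref{fields}\,\textbf{ii}, both the change of $W$ and its linear part are bounded in $H^m$ by $\cP_m[\xi]_{m-1}$. Therefore
\[
\|\mathcal Q(\xi)\|_{\cY^m}\le\cP_{m+2}[\xi]_{m-1}\le\cP_{m+2}\,\varrho^{1/(m-4)}.
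\]
By Proposition \ref{linear}, the map $\xi\mapsto-L^{-1}(\Phi(X)+\mathcal Q(\xi))$ preserves the set and is a contraction.

\textbf{ii}. Suppose that $\langle X\rangle_m<\infty$, and differentiate $\Phi(X)=0$ in $y_i$. A change of labels does not change $W$. Hence $L_0\partial_iX$ consists only of the term produced by $\partial_iQ_0$, which is bounded in $\cY^m$ by $\cP_m$. Subtract from $\partial_iX$ the linear interpolation of its values at $t=0$ and $t=T$. Existence in $\mathcal X^m$ and uniqueness in $\mathcal X^0$ give
\[
[\partial_iX]_m\le\cP_m\bigl(1+\|X(T)-\mathrm{id}\|_{H^{m+1}}\bigr).
\]
The estimate follows by induction on $m$. Time derivatives are recovered from the equations.\epf

The last estimate loses no derivatives. This is what will allow us to iterate in $C^\infty$.

\section{Waves}\label{sec:waves}

Throughout this section $X$ is a smooth admissible solution.

\subsection{The amplitude equation}
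Fix a label $y$. A \textbf{material vector} is a curve $\tau=\partial X\tau_0$ with $\tau_0$ constant. Define
\[
g(\tau)_i=\gamma(D_\tau Q,F_{i\mu}v^\mu).
\]
For a variation with $\xi(0)=0$ and frozen field, the covariant variation of the charge is $\sq=\delta q+[A_i\xi_i,q]$. It satisfies
\[
\dot\sq+[A_\mu v^\mu,\sq]=[F_{\mu i}v^\mu\xi_i,q],\qquad\sq(0)=0.
\]
The same differential equation holds for $D_\tau Q$, with $\xi=\tau$. It follows that
\begin{gather}
f_0\xi=\gamma(\sq,F_{\cdot\mu}v^\mu)+Z_0\xi+Z_1\dot\xi,\qquad\ddot\tau+\Pi\tau=g(\tau)+Z_0\tau+Z_1\dot\tau,\label{tau}\\
\Bigl|\frac d{dt}D_\tau Q\Bigr|+\Bigl|\frac d{dt}g(\tau)\Bigr|\le C(|D_\tau Q|+|\tau|),\label{slow}
\end{gather}
where the matrices $Z_0,Z_1$ are bounded by $C$ and $Z_1$ is skew.

As for the plane waves of \cite{CC}, we look for displacements $\xi=a\tau$. By \eqref{tau},
\begin{equation}\label{res}
\ddot\xi+\Pi\xi-f_0\xi=\ddot a\tau+2\dot a\dot\tau+a\,g(\tau)-\dot aZ_1\tau-\gamma(\sq,F_{\cdot\mu}v^\mu).
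\end{equation}
The \textbf{amplitude equation} requires this vector to be orthogonal to $\tau$. With $r=|\tau|$ and $b=ar$, it reads
\begin{equation}\label{amp}
\ddot b=Vb+\int_0^tO(1)\,b(t')\,dt',\qquad V=\frac{\ddot r}r-\frac{\tau\cdot g(\tau)}{r^2}.
\end{equation}
If $\varphi$ is the polar angle of $\tau$, then \eqref{tau} gives
\[
V=\dot\varphi^2-\frac{\tau\cdot\Pi\tau}{r^2}+O(1+|\dot\varphi|)\ge-\kappa_1-C.
\]

\begin{lemma}\label{ode}
\begin{itemize}
\item[\bf i] If $b$ solves \eqref{amp} with $b(0)=0<\dot b(0)$, then $b>0$ on $(0,T]$, $b(t')\le2b(t)$ for $t'\le t$, and $\dot b/b\ge-1/(T-t)$.
\item[\bf ii] Let $\phi$ be Lipschitz and nonincreasing, with $\dot\phi^2\le V$ wherever $\dot\phi\ne0$. If a source $\mathsf r$ is added to \eqref{amp}, there is a unique solution with $b(0)=b(T)=0$, and $\|e^\phi b\|_{H^1}\le C\|e^\phi\mathsf r\|_{L^2}$.
\end{itemize}
\end{lemma}
\pf \textbf{i}. Let $\kappa=\kappa_1+C'$ with $C'$ large, and solve $\ddot Y=-\kappa Y$ with $Y(0)=1$, $\dot Y(0)=0$. By \eqref{cost}, $\frac12\le Y\le1$ and $\dot Y\ge-1/(2(T-t))$. As long as $b/Y$ increases, we have $0\le b(t')\le2b(t)$, and hence $\ddot b\ge-\kappa b$. Then $\dot bY-b\dot Y$ is nondecreasing and stays positive. So $b/Y$ increases on all of $[0,T]$, which gives the assertions.

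\textbf{ii}. Multiply the equation by $e^{2\phi}b$ and put $b_\phi=e^\phi b$. The differential part gives $\int\dot b_\phi^2+(V-\dot\phi^2)b_\phi^2$. By \eqref{cost}, this is at least $\frac12\int\dot b_\phi^2$. The memory term is absorbed because $\phi(t)\le\phi(t')$ for $t'\le t$. Existence follows from uniqueness.\epf

By \textbf{i}, $|\sq|\le C|b|$ for a solution with $a(0)=0$, and the memory term in \eqref{amp} is $O(b)$. Thus
\begin{equation}\label{aform}
\frac d{dt}(r^2\dot a)=\bigl(-\tau\cdot g(\tau)+O(r^2)\bigr)a.
\end{equation}
Let $\sigma$ be a second material vector, independent of $\tau$, and define the covector $\zeta$ by $\zeta(\tau)=0$, $\zeta(\sigma)=1$. Let $\nu=\zeta/|\zeta|$. The tensor product of the vector \eqref{res} with $\zeta$ equals $h\,\nu\otimes\nu$, where
\begin{equation}\label{h}
h=2\dot a\,\zeta(\dot\tau)+a\,\zeta(g(\tau))+O\bigl(r|\zeta|(|a|+|\dot a|)\bigr).
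\end{equation}

\subsection{Adding a wave}
Take $\tau,\sigma,a$ as above at the label $y=0$, with $a(0)=0$. We make two assumptions.
\begin{itemize}
\item[(W1)] $X$ is admissible with constants $(K-1,\delta_0/2)$, for functions $\kappa_1,\kappa_2$ that also satisfy
\begin{gather*}
\Pi(t,0)-h\,\nu\otimes\nu\le\kappa_1,\\
\sup_x(|\nabla v|+|DQ|)+|\zeta|\bigl(r|\dot a|+|\sq-aD_\tau Q|\bigr)\le\kappa_2.
\end{gather*}
\item[(W2)] There are $\mathcal E\ge1$ and a closed interval $I\subset(0,T)$ such that $V\ge(2\mathcal E/|I|)^2$ on $I$.
\end{itemize}

\begin{proposition}\label{wave}
There are constants $m_0,C_0$ with the following property. Let $R\ge C_0$ be an upper bound for $\langle X\rangle_{m_0}$, $|\tau(0)|^{\pm1}$, $|\zeta(0)|^{\pm1}$, $|\sigma(0)|$, $|a(T)|$, $\mathcal E$, $|I|^{-1}$ and $(T-\sup I)^{-1}$. If $\lambda\ge R^{C_0}$ and $\mathcal E\ge C_0\log\lambda$, there is a smooth admissible solution $X^+$ on $[0,T]$, with the same $(Q_0,W_0)$, such that:
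\begin{itemize}
\item[\bf i] The quantities $\dot X$, $\ddot X$, $q$, $W\circ X$, $\nabla W\circ X$ change by at most $R^{-1}$, and one may take $\kappa_i^+=\kappa_i+R^{-1}$.
\item[\bf ii] At $y=0$, up to errors $R^{-1}$, the following holds. In $C^2([0,T])$ we have $\tau^+=\tau$ and $\sigma^+=\sigma+a\tau$. Moreover $\Pi^+=\Pi-h\,\nu\otimes\nu$. The vectors $D_\tau Q$ and $g(\tau)$ are unchanged, while $D_\sigma Q$ and $g(\sigma)$ change by $O(|b|)$.
\item[\bf iii] $\langle X^+\rangle_m\le(\lambda+\langle X\rangle_m)^{C_m}$ for every $m\ge4$.
\item[\bf iv] For every $m$ there are $m',C_m$ such that $\|\dot X^+(0)-\dot X(0)\|_{H^m}\le\lambda^{-1/2}$ whenever $\lambda\ge(R+\langle X\rangle_{m'})^{C_m}$ and $\mathcal E\ge C_m\log\lambda$.
\end{itemize}
\end{proposition}

\pf \textit{Step 1: the final position.} Let $\ell=R^{-C_1}$, with $C_1$ a large constant. Choose a cutoff $0\le\chi\le1$ supported in $|y|\le\ell$, with $\chi(0)=1$. Choose an even periodic function $\Sigma$ with
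\[
\Sigma''(0)=1,\qquad-\ell\le\Sigma''\le1.
\]
The derivatives of $\chi$ and $\Sigma$ can be bounded by powers of $\ell^{-1}$.

Put $\zeta_0=\zeta(0)$ and $\theta=\lambda\zeta_0\cdot y$. Let $\Psi$ be the time one flow of the constant multiple of $\nabla^\perp(\chi\Sigma(\theta))$ whose leading term is $\lambda^{-1}a(T)\chi\Sigma'(\theta)\tau_0$. Since $\zeta_0\cdot\tau_0=0$, this flow solves an equation in $(y,\theta)$ with right hand side of order $\lambda^{-1}$. Thus $\Psi$ is a smooth function of $(y,\theta)$, it preserves area for every shift of the phase, and
\[
\Psi=y+\lambda^{-1}a(T)\chi\Sigma'(\theta)\tau_0+O(R^C\lambda^{-2}).
\]
We prescribe $X^+(T)=X(T)\circ\Psi$.

\textit{Step 2: profiles.} Let $\phi$ equal $\mathcal E$ before $I$, vanish after $I$, and be affine on $I$. For $C_1$ large, Lemma \ref{ode}\,\textbf{ii} applies at every label with $|y|\le\ell$. A \textbf{profile} is a function $U(t,y,\theta)$, periodic in $\theta$, with mean $\overline U$ and oscillating part $\widetilde U$. We write $U=\cO(\lambda^{-i})$ if $\widetilde U$ is supported in $|y|\le\ell$ and
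\[
|\partial^k\overline U|+e^{\phi}|\partial^k\widetilde U|\le R_*^C\lambda^{-i},\qquad R_*=R+\langle X\rangle_{m'},
\]
for all derivatives in $(t,y,\theta)$ that will be used. Only finitely many steps will be performed, so a finite $m'$ suffices. These classes are stable under multiplication.

The unknowns are profiles for $X$, $q$ and $\sW=W\circ X$. With the bracket $\{U,U'\}=\partial_1U\partial_2U'-\partial_2U\partial_1U'$, the residuals are
\begin{align*}
\cR_0&=\int\overline{\partial X^T(\ddot X-f)}\,dy,&\cR_1&=\sum_l\{\ddot X_l-f_l,X_l\},\\
\cR_2&=\{X_1,X_2\}-1,&\cR_3&=\dot q-f_*,
\end{align*}
\[
\cR_4=\{X_1,X_2\}(\dot\sW-\mathcal N-j)-(\cL^1+\dot X_1)\{\sW,X_2\}-(\cL^2+\dot X_2)\{X_1,\sW\}.
\]
Here $\partial_y$ acts as $\partial_y+\lambda\zeta_0\partial_\theta$. Each term contains at most one bracket. \textit{A bracket produces only one factor of $\lambda$}, and that factor accompanies a $\theta$-derivative of one entry and a slow derivative of the other.

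We say that an approximation has \textbf{order $i$} if it differs from the given solution by $\cO(\lambda^{-1})$, all residuals are $\cO(\lambda^{-i})$, and $\widetilde\cR_3=\cO(\lambda^{-i-1})$. We also require the prescribed values of the path at $t=0,T$ and $q(0)=Q_0$. Then $\cR_2$ vanishes at both ends.

To start, add $X(T)\circ\Psi-X(T)$ to $X$, multiplied by a cutoff in time that equals one at $T$ and is supported after $I$. This approximation has order $0$, and its mean residuals are already $\cO(\lambda^{-1})$. We pass from order $i$ to order $i+1$ by two corrections.

\smallskip
(a) If $i\ge1$, cancel the mean residuals by a correction independent of $\theta$ that solves the equations linearized at the given solution. To do so, first solve \eqref{var} forward with $\xi=0$ and the sources given by $\overline\cR_3,\overline\cR_4$. Then apply Proposition \ref{linear}. This is allowed because $\overline\cR_1$ is a curl, and $\overline\cR_2$ is a divergence that vanishes at both ends. The correction is $\cO(\lambda^{-i})$.

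The only new errors of order $\lambda^{-i}$ occur in $\cR_1,\cR_2,\cR_4$. They are linear in the $\theta$-derivative of the approximation, with coefficients independent of $\theta$, and so have zero mean. All mean residuals are now $\cO(\lambda^{-i-1})$, and $\widetilde\cR_3$ is still $\cO(\lambda^{-i-1})$.

\smallskip
(b) Add a correction $(\xi,\delta q,\delta\sW)=\cO(\lambda^{-i-1})$ with zero mean. Up to errors allowed at order $i+1$, it changes the residuals by
\begin{equation}\label{osc}
\begin{aligned}
\cR_1&:\ c_0\lambda\,\partial_\theta\,\tau\cdot(\ddot\xi+\Pi\xi-\delta f),&\qquad\cR_2&:\ \lambda\,\partial_\theta\,\zeta(\xi),\\
\cR_4&:\ -\lambda\bigl(\cL(\zeta)+\zeta(\dot X)\bigr)\partial_\theta(\delta\sW-\nabla W\xi),&\qquad\cR_3&:\ \delta\dot q-\delta f_*.
\end{aligned}
\end{equation}
Here $|c_0|=|\zeta_0|/|\tau_0|$, and $\tau,\zeta$ are extended to nearby labels with the same initial values.

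The equation for $\cR_2$ determines $\zeta(\xi)$, which vanishes at $t=0,T$. The equation for $\cR_4$ determines $\delta\sW-\nabla W\xi$, since $|\dot X|\le\frac12$ makes its matrix invertible. We solve the equation for $\cR_3$ with zero initial value. Then $\delta f$ equals $f_0\xi$ plus known terms. The remaining equation is \eqref{amp} with a source, for the component of $\xi$ along $\tau$. We solve it by Lemma \ref{ode}\,\textbf{ii}. Differentiating it in $(y,\theta)$, and using it to express time derivatives, gives the weighted bounds. The new approximation has order $i+1$.

\smallskip
\textit{Step 3: the leading term.} After the first correction (b), the oscillating term of order $\lambda^{-1}$ is annihilated by the operators in \eqref{osc}. By uniqueness, its displacement is
\[
\lambda^{-1}\chi(y)\Sigma'(\theta)\,a(t,y)\tau(t,y),
\]
where $a(t,y)$ solves the amplitude equation with $a(0,y)=0$ and $a(T,y)=a(T)$. For this term $\delta\sW=\nabla W\xi$. All other terms are either $\cO(\lambda^{-2})$, or independent of $\theta$ and $\cO(\lambda^{-1})$.

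Set $\theta=\lambda\zeta_0\cdot y$ and $\varsigma=\chi\Sigma''(\theta)$. Up to errors $R_*^C\lambda^{-1}$, the new Jacobian is $\partial X(\mathrm I+\varsigma a\,\tau_0\otimes\zeta_0)$. Its inverse is $(\mathrm I-\varsigma a\,\tau_0\otimes\zeta_0)\partial X^{-1}$. The chain rule and \eqref{res} show that $\nabla W\circ X$ is unchanged, and that $\Pi$, $\nabla v$ and $DQ$ change by
\begin{equation}\label{changes}
-\varsigma h\,\nu\otimes\nu,\qquad\varsigma\dot a\,\tau\otimes\zeta,\qquad\varsigma(\sq-aD_\tau Q)\otimes\zeta.
\end{equation}
By Lemma \ref{ode}\,\textbf{ii}, the coefficients in \eqref{changes} have $y$-derivatives bounded by $R^C$, with $C$ independent of $C_1$. So they may be replaced by their values at $y=0$, and $\varsigma$ by its positive part, at the cost of an error $R^C\ell$. The same holds for $\Pi$ on the support of $\chi$. Since $\varsigma(0)=1$ and the largest eigenvalue is a convex function, (W1) yields \textbf{i} and \textbf{ii} for the approximation, with much smaller errors than stated.

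\textit{Step 4: the exact solution.} Fix $m\ge7$, and let $X^\circ$ be the approximation of order $N$. If $\lambda\ge R_*^C$, then $\langle X^\circ\rangle_k\le\lambda^{k+1}$ for $k\le2m+2$. This exponent does not depend on $N$. The initial value of $\sW$ differs from $W_0$ by $O(R_*^Ce^{-\mathcal E})$, which is at most $\lambda^{-N}$ if $\mathcal E\ge C\log\lambda$. The integral in $y$ of an oscillating profile is $O(\lambda^{-N})$ after repeated integration by parts.

By the stability property of \S\ref{sec:fields}, $X^\circ$ is admissible and $\|\Phi(X^\circ)\|_{\cY^m}$ is smaller than any prescribed power of $\lambda^{-1}$, once $N$ is large. Proposition \ref{exact}\,\textbf{i} gives a solution whose distance to $X^\circ$ in $[\cdot]_{m-1}$ is also smaller than any prescribed power of $\lambda^{-1}$.

We define $X^+$ by taking $m=7$ and a fixed large $N$. This determines $m_0$ and $C_0$, and proves \textbf{i} and \textbf{ii}. Part \textbf{iii} follows from Proposition \ref{exact}\,\textbf{ii}, since $\|\Psi-\mathrm{id}\|_{C^m}\le\lambda^{C_m}$.

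For larger $m$ and $N$, under the assumptions of \textbf{iv}, the solution just found lies in the uniqueness set used to define $X^+$. Hence it equals $X^+$. At $t=0$, the mean corrections contribute at most $R_*^C\lambda^{-1}$ to the $H^{m-1}$ norm of the velocity, and the oscillating ones at most $R_*^C\lambda^me^{-\mathcal E}$. Since $m$ is arbitrary, this proves \textbf{iv}.\epf

\section{Amplification by a pair of waves}\label{sec:pair}

\subsection{The configuration to be reproduced}
On $0\le s\le2$ consider the two \textbf{models}
\begin{equation}\label{models}
\begin{aligned}
(\sx,\sz)&=\bigl(s^2/2,\ 1-s^2/2\bigr),\\
(\sx,\sz)&=\bigl((1+s)\log(1+s)-s,\ 1-\log(1+s)\bigr).
\end{aligned}
\end{equation}
In both, $\sx\asymp s^2$, and $\sz$ is decreasing, with a simple zero in $(1.4,1.8)$ at which $\sx=1$. Moreover
\begin{equation}\label{Vmodel}
\sx''/\sx+\sz/\sx^2\asymp s^{-4},
\end{equation}
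since the left hand side equals $\sx^{-2}$ in the first model and $(1+s)^{-1}\sx^{-2}$ in the second.

For small $\psi>0$, put $\epsilon=\psi^{50}$. We use the time $s$ defined by $t=T+(s-2)\epsilon$. Primes denote $d/ds$, and $\sg=-\epsilon^2g$.

\begin{definition}
A solution on $[0,T]$, $T\ge2\epsilon$, is \textbf{in position $\psi$} if there are an orthonormal frame $(e_1,e_2)$ and material vectors $\tau,\sigma$ at $y=0$, with $\tau\wedge\sigma=\psi$ in this frame, such that on $0\le s\le2$:
\begin{itemize}
\item[(P1)] $(\tau_1,\tau_2/\psi)$ is within $\psi^{1/4}$ of one of the models in $C^2$, and $(\sigma_1,\sigma_2/\psi)$ is bounded by $10$ in $C^2$;
\item[(P2)] $|\sg_1(\tau)|$ and $|\psi\sg_2(\tau)-1|$ are at most $\psi^{1/4}$, while $|\sg_1(\sigma)|$ and $|\psi\sg_2(\sigma)|$ are at most $1$;
\item[(P3)] $\epsilon^2(|D_\tau Q|+|D_\sigma Q|)\le\psi^{-2}$.
\end{itemize}
\end{definition}

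Let $X$ be a smooth solution in position $\psi$, admissible with constants $(K-2,\delta_0/4)$. Put
\[
\hat\psi=\psi^{1.01},\quad\Delta=\psi^{1/2},\quad S=\frac1{\hat\psi\Delta}=\psi^{-1.51},\quad\Lambda=e^{\sqrt{\log(1/\psi)}},\quad s_0=\frac1\Lambda.
\]
We shall apply Proposition \ref{wave} twice. We assume that each time its parameters can be chosen with $\lambda\ge R^{C_0}$ and
\begin{equation}\label{sizes}
\Lambda^{2/5}\le\log R\le\log\lambda\le\Lambda^{3/5}.
\end{equation}
This will be verified in \S\ref{sec:iteration}. Every power of $\Lambda$ is $\psi^{-o(1)}$, whereas $R^{-1}$ and $R^Ce^{-c\Lambda}$ are smaller than every power of $\psi$. The error terms in \eqref{amp}, \eqref{aform} and \eqref{h} acquire a factor $\epsilon$ in the new time. We omit the resulting errors, all $O(\psi^{20})$, in the material vectors, in $\sg$, and in $V$ and $h$. From now on $V$ and $h$ denote $\epsilon^2V$ and $\epsilon^2h$.

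By (P1) and (P2), $\tau\cdot\sg(\tau)=\sz+O(\psi^{1/4})$. So this function vanishes at a time $s_*$ within $O(\psi^{1/4})$ of the zero of $\sz$. Rotate the frame by $O(\psi^{5/4})$ and rescale $\tau$ by $1+O(\psi^{1/4})$ so that $\tau(s_*)=e_1$. Replace $\sigma$ by the material vector with $\sigma(s_*)=e_2$. This vector is a combination of the old ones with coefficients $O(\psi^{-1})$. Now $\tau\wedge\sigma=1$, and
\begin{equation}\label{frame}
\begin{gathered}
(\tau_1,\tau_2/\psi)=(\sx,\sz)+O(\psi^{1/4}),\qquad\sigma=(O(\psi^{-1}),O(1))\qquad\text{in }C^2,\\
\sg(\tau)=(0,\Theta_0),\qquad\psi\Theta_0=1+O(\psi^{1/4}),\qquad\sg(\sigma)=(O(\psi^{-1}),O(\psi^{-2})).
\end{gathered}
\end{equation}
The vector $\sg(\tau)$ is constant, up to omitted errors, by \eqref{slow} and (P3). Put $u=s-s_*$. We restrict the solution to $[0,\hat T]$, where $\hat T$ corresponds to $u=3\Delta$.

\subsection{The first wave}
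Let $\alpha>0$ solve the amplitude equation for $\tau$, with $\alpha=0$ at $t=0$. Put $b_A=\alpha r$ and $\alpha_*=\alpha(s_*)$. By \eqref{Vmodel} and \eqref{frame},
\[
r\asymp s^2,\qquad V_A=\frac{r''}r+\frac{\tau\cdot\sg(\tau)}{r^2}\asymp s^{-4}\qquad(s\ge s_0).
\]
Thus (W2) holds with $\mathcal E=c\Lambda$ on the interval $s_0\le s\le2s_0$.

The function $Y=b_A'/b_A$ satisfies $Y'=V_A-Y^2$, and $Y(s_0)\ge-C$ by Lemma \ref{ode}. Comparison with constant coefficients on $[s_0,4s_0]$ and on $[s/2,s]$ gives
\begin{equation}\label{riccati}
Y\ge c\Lambda^2\quad(2s_0\le s\le4s_0),\qquad0\le Y\le Cs^{-2}\quad(s\ge2s_0).
\end{equation}
So $b_A$ grows by a factor $e^{c\Lambda}$ on each of $[2s_0,3s_0]$ and $[3s_0,4s_0]$. By Lemma \ref{ode}, $b_A\le Ce^{-c\Lambda}\alpha_*$ at all times before $s=3s_0$, back to $t=0$. By \eqref{amp} and interpolation, the derivatives of $\alpha$ and the increments \eqref{changes} are then at most $R^Ce^{-c\Lambda}\alpha_*$. We may disregard these \textbf{early times}.

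Integrating \eqref{aform}, and using $\alpha\le C\Lambda^2\alpha_*$, we get
\begin{equation}\label{alphap}
r^2\alpha'(s)=\int_{2s_0}^s\sz\,\alpha\,ds'+O(\psi^{1/5})\alpha_*.
\end{equation}
Together with \eqref{riccati}, this gives $\alpha'(s_*)\asymp\alpha_*$. We normalize $\alpha$ by $\alpha'(s_*)=S$. Then $\alpha_*\asymp S$. The quantities $\alpha,\alpha',\alpha''$ are $O(S)$ for $s\ge\frac12$, and $O(S\Lambda^C)$ for $s\ge s_0$. Put $\sa=\alpha_*-\alpha$. By \eqref{alphap}, $\alpha$ is increasing up to $s_*$ apart from an error $o(S)$. Hence
\[
\sa\asymp S|u|\qquad(s_0\le s\le s_*).
\]

We add the wave with amplitude $a=-\alpha$. Here $\zeta=\tau\wedge\cdot\,$ and $\tau\wedge\tau'=O(\psi)$. So \eqref{h} gives
\begin{equation}\label{hA}
h_A=-2\alpha'\,\tau\wedge\tau'+\alpha\,\tau\wedge\sg(\tau)=(1+o(1))\,\Theta_0b_A\qquad(s\ge2s_0).
\end{equation}
Since $h_A>0$, the function $\kappa_1$ need only be increased by omitted errors. By (P3), it is enough to increase $\kappa_2$ by $\epsilon^{-2}\psi^{-5}$ for $s\ge0$. This adds $O(\epsilon\psi^{-5})$ to \eqref{cost}. Thus (W1) holds, and Proposition \ref{wave} applies.

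\subsection{The second wave}
For the new solution, $\tau$ is unchanged and $\rho=\sigma+\sa\tau$ is a material vector. By \eqref{frame},
\begin{equation}\label{grho}
\begin{gathered}
\sg(\rho)=\sg(\sigma)+\alpha_*\sg(\tau)=\bigl(O(\psi^{-1}),\ \Theta(1+O(\psi^{1/2}))\bigr),\\
\Theta:=\alpha_*\Theta_0\asymp S/\psi.
\end{gathered}
\end{equation}
Note that $\Theta/S^2\asymp\psi^{0.51}$. Since $\sigma_1$ and $\tau_2$ vanish at $u=0$, we have
\begin{equation}\label{rhofar}
|\rho|\asymp S|u|r,\qquad|\rho_2|\lesssim1+S\psi u^2\qquad(s\ge s_0,\ u\le-1/S).
\end{equation}
For $|u|\le3\Delta$, with $\varepsilon=\psi^{0.49}$,
\begin{equation}\label{rhonear}
\begin{gathered}
\rho_1=-Su(1+O(\varepsilon)),\qquad\rho_1'=-S(1+O(\varepsilon)),\qquad\rho_1''=O(S),\\
|\rho_2-1|+\Delta|\rho_2'|+\Delta^2|\rho_2''|\lesssim\varepsilon.
\end{gathered}
\end{equation}

Let $\beta>0$ solve the amplitude equation for $\rho$, with $\beta=0$ at $t=0$. Put $b_B=\beta|\rho|$ and $\Omega=|\rho|^2\beta'$, so that
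\begin{equation}\label{Omega}
\Omega'=\rho\cdot\sg(\rho)\,\beta,\qquad\Omega=b_B'|\rho|-b_B|\rho|'.
\end{equation}
We follow $\beta$ through three periods.

\medskip\noindent{\bf Amplification.} Let $s\ge s_0$ and $u\le-\frac12$. Then $\sigma/\sa=O(\psi^{1/2}\Lambda^C)$ in $C^2$. Up to errors of this size, \eqref{aform} and \eqref{frame} give
\[
\frac{|\rho|''}{|\rho|}=\frac{(\sa r)''}{\sa r}=\frac{r''}r-\frac{\alpha\,\tau\cdot\sg(\tau)}{\sa r^2},\qquad\frac{\rho\cdot\sg(\rho)}{|\rho|^2}=\frac{\alpha_*\,\tau\cdot\sg(\tau)}{\sa r^2}.
\]
Adding, we find $V_B=V_A+O(\psi^{1/3})$. Therefore (W2) and \eqref{riccati} also hold for $b_B$, and early times may again be disregarded. The Wronskian of $b_A$ and $b_B$ has derivative $(V_B-V_A)b_Ab_B$, and both functions increase for $s\ge2s_0$. By \eqref{riccati},
\begin{equation}\label{ratio}
|(\log(b_B/b_A))'|\le C\psi^{1/3}+C\Lambda^2e^{-c\Lambda}\qquad(s\ge3s_0,\ u\le-\tfrac12).
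\end{equation}
In this period $|\Omega|\lesssim S\Lambda^Cb_B$, and at $u=-\frac12$ the factor $\Lambda^C$ can be dropped.

\medskip\noindent{\bf Approach to the overturning.} Let $-\frac12\le u\le-1/S$. By \eqref{grho} and \eqref{rhofar}, $|\rho\cdot\sg(\rho)|\lesssim\Theta+S^2u^2$. By Lemma \ref{ode}, $\beta(u')\lesssim b_B(u)/(S|u'|)$ for $u'\le u$. Integration of \eqref{Omega} gives
\begin{equation}\label{Oup}
|\Omega|\lesssim(S+\Theta S^{-1}\log S)\,b_B\lesssim Sb_B.
\end{equation}
Let $u_1=c_1\Theta^{-1/2}$, with $c_1$ a small constant. Then $1/S\ll u_1\ll\Delta$. On $[-u_1,-1/S]$ we have $-|\rho|'/|\rho|\ge1/(3|u|)$ by \eqref{rhonear}, and $b_B'/b_B\ge-1/\Delta$ by Lemma \ref{ode}. Hence
\begin{equation}\label{Olow}
\Omega\asymp Sb_B\qquad(-u_1\le u\le-1/S),
\end{equation}
with constants independent of $c_1$.

\medskip\noindent{\bf Cancellation of the shear.} Let $-1/S\le u\le3\Delta$. Here $\rho\cdot\sg(\rho)=\Theta(1+O(\varepsilon))$. So $\Omega$ and $\beta$ increase, and \eqref{Omega}, \eqref{Olow} give
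\[
0<\frac{\beta'}\beta\lesssim\frac{S+\Theta|u|}{1+S^2u^2}.
\]
The integral of the right hand side is $O(1)$ over the whole period and $O(\psi^{1/2})$ over $u\ge\psi$. Thus, with $\beta_*=\beta(u=\Delta)$, we have $\beta\asymp\beta_*$ throughout and $\beta=\beta_*(1+O(\psi^{1/2}))$ for $u\ge\psi$. Since $S/(\Theta\Delta)\asymp\psi^{1/2}$, it follows that
\[
\Omega=\Theta\beta_*u\,(1+O(\varepsilon))\qquad(\Delta\le u\le3\Delta).
\]
We normalize $\beta$ by $\beta_*=\hat\psi S^2/\Theta\asymp\psi^{1/2}$. Then \eqref{rhonear} and \eqref{Omega} give
\begin{equation}\label{beta}
\beta'=\frac{\hat\psi}u(1+O(\varepsilon)),\qquad\beta''=-\frac{\hat\psi}{u^2}(1+O(\varepsilon))\qquad(\Delta\le u\le3\Delta).
\end{equation}
By Lemma \ref{ode}, $b_B\lesssim\psi^{1/2}$ for $u\le0$. With \eqref{ratio} and \eqref{hA}, this yields
\begin{equation}\label{small}
\Theta b_B\lesssim\psi^{1/2}h_A\qquad(3s_0\le s\le s_*).
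\end{equation}

\subsection{The pressure}
We apply Proposition \ref{wave} to the pair $(\rho,\tau)$, with amplitude $-\beta$. Now $\zeta=-\rho\wedge\cdot\,$, so
\begin{equation}\label{hB}
h_B=2\Omega\,\frac{\rho\wedge\rho'}{|\rho|^2}-\beta\,\rho\wedge\sg(\rho).
\end{equation}
The second term is always $O(\Theta b_B)$, and it is positive for $u\ge1/S$. For $-u_1\le u\le3\Delta$ we have $\rho\wedge\rho'\asymp S$, so the first term is positive. For $-u_1\le u\le1/S$ it is at least $cb_B/(u^2+S^{-2})$, by \eqref{Olow}. If $c_1$ is small, we conclude that $h_B\ge0$ for $u\ge-u_1$.

For $u\le-u_1$, direct differentiation of $\rho=\sigma+\sa\tau$ gives
\[
\frac{|\rho\wedge\rho'|}{|\rho|^2}\lesssim\frac1{Su^2}+\psi\quad(u\ge-\tfrac12),\qquad\frac{|\rho\wedge\rho'|}{|\rho|^2}\lesssim\psi\Lambda^C\quad(u\le-\tfrac12).
\]
By the bounds for $\Omega$, we get $|h_B|\lesssim\Theta b_B$. Then $|h_B|\le h_A/4$ by \eqref{small}. The angle between $\tau$ and $\rho$ has sine $1/(r|\rho|)$. Therefore, as quadratic forms,
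\[
-h_A\,\nu_A\otimes\nu_A-h_B\,\nu_B\otimes\nu_B\le\frac{2|h_B|}{r^2|\rho|^2}\lesssim\frac{\psi^{1/2}\Theta\Lambda^C}{S^2u^2}.
\]
By Proposition \ref{wave}\,\textbf{ii} for the first wave, it suffices to add $\epsilon^{-2}$ times the last expression to $\kappa_1$, for $u\le-u_1$ and $s\ge3s_0$. This increases \eqref{cost} by at most
\[
C\psi^{1.01}\Lambda^C\int_{u_1}^2\frac{3\Delta+u}{u^2}\,du\lesssim\psi^{0.255}\Lambda^C.
\]
We also have $\epsilon^2|D_\rho Q|\lesssim S\psi^{-2}$ and $b_B\lesssim\psi^{1/2}S\Delta$. So it is again enough to increase $\kappa_2$ by $\epsilon^{-2}\psi^{-5}$ for $s\ge0$. Thus (W1) holds, and the second wave can be added.

\subsection{The new configuration}
After the second wave, the material vector $\tau$ has become $\tau-\beta\rho$ and $\rho$ is unchanged. Consider the material vectors
\[
\hat\tau=\tau+(\hat\psi+\beta_*-\beta)\rho,\qquad\hat\sigma=\hat\psi\rho.
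\]
They satisfy $\hat\tau\wedge\hat\sigma=\hat\psi$. The new time scale is $\hat\epsilon=\hat\psi^{50}=\epsilon\Delta$, and the new time is $\hat s=u/\Delta-1$. By \eqref{rhonear} and \eqref{beta}, up to errors $O(\varepsilon)$ in $C^2([0,2])$,
\begin{gather*}
\hat\tau_2/\hat\psi=1-\log(1+\hat s),\qquad\hat\tau_1=1-(1+\hat s)\bigl(1-\log(1+\hat s)\bigr),\\
(\hat\sigma_1,\hat\sigma_2/\hat\psi)=(-1-\hat s,1).
\end{gather*}
This is the second model in \eqref{models}, so (P1) holds.

Next, $\hat\sg=\Delta^2\sg$ and $\Delta^2\beta_*\Theta=1/\hat\psi$. By \eqref{grho},
\begin{align*}
\hat\sg(\hat\tau)&=\Delta^2\bigl(\sg(\tau)+(\hat\psi+\beta_*)\sg(\rho)\bigr)=\bigl(O(\psi^{1/2}),\ \hat\psi^{-1}(1+O(\psi^{1/2}))\bigr),\\
\hat\sg(\hat\sigma)&=\Delta^2\hat\psi\,\sg(\rho)=\bigl(O(\psi),\ \hat\psi^{-1}O(\psi^{1/2})\bigr).
\end{align*}
This gives (P2). Finally,
\[
\hat\epsilon^2(|D_{\hat\tau}Q|+|D_{\hat\sigma}Q|)\lesssim\Delta^2\beta_*S\psi^{-2}\asymp\psi^{-2.01},
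\]
which is less than $\hat\psi^{-2}$ for small $\psi$. This gives (P3). The computations of this section prove the following statement.

\begin{proposition}\label{round}
Let $\psi$ be small, and let $X$ be a smooth solution in position $\psi$, admissible with constants $(K-2,\delta_0/4)$. Under assumption \eqref{sizes}, two applications of Proposition \ref{wave}, each with $\mathcal E=c\Lambda$, give a solution in position $\psi^{1.01}$ on an interval $[0,\hat T]$ with $T-\epsilon<\hat T<T$. Each quantity in the definition of admissibility increases by at most $\psi^{1/5}$.
\end{proposition}

\section{The Blow-up Theorem}\label{sec:blowup}

\subsection{The initial solution}\label{sec:initial}
Let $\Gamma$ be a smooth curve in $\mathfrak g$ with $\mathbf e=\Gamma'(0)\ne0$. After a linear change of parameter, $|\mathbf e|=1$. For small $\psi$, put $T=2\epsilon$ and $\varpi=\sqrt{1+\psi^2}$. Define the frame $(e_1,e_2)$ by
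\[
\varpi\,\partial_1=-e_1+\psi e_2,\qquad\varpi\,\partial_2=\psi e_1+e_2.
\]
In this subsection, components refer to $(\partial_1,\partial_2)$, and all fields depend only on $(t,x_2)$.

Choose an odd function $\vartheta$, supported in $|x_2|\le\epsilon$, with
\[
-1\le\vartheta'\le\vartheta'(0)=\varpi^3\psi^{-2}\epsilon^{-2}
\]
and with derivatives bounded by powers of $\psi^{-1}$. Then $\|\vartheta'\|_{L^1}\le4\epsilon$. Set $v_0=0$ and $Q_0=\Gamma(\vartheta(x_2))$, and let $\mathbf N$ be the central part of the mean of $Q_0$. The mean of $Q_0-\mathbf N$ lies in $[\mathfrak g,\mathfrak g]$. It can be written as $\sum_{l\ge1}[a_l,b_l]$, with $a_l,b_l$ bounded independently of $\psi$.

Take fixed functions $\phi_0,\phi_1,\dots$ of $x_2$ with disjoint supports, such that $\phi_0=1$ near $0$ and $\int\phi_l^2=1$ for $l\ge1$. At $t=0$ put
\[
A_1=\sum_{l\ge1}\phi_la_l,\qquad A_2=0,\qquad E_1=-\frac\psi\varpi\phi_0\,\mathbf e+\sum_{l\ge1}\phi_lb_l.
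\]
The Gauss law $\partial_2E_2=Q_0-\mathbf N-[A_1,E_1]$ then has a periodic solution with $E_2(0)=-\mathbf e/\varpi$. Thus $E=-\mathbf e\,e_2$ at the origin, and $W_0$ is bounded in $C^1$ uniformly in $\psi$.

The flow has the form $X=(y_1+d_1(t,y_2),\ y_2+d_2(t))$, with
\[
\ddot d_1=f_{(1)},\qquad\ddot d_2=\int f_{(2)}\,dy_2,
\]
where $f_{(1)},f_{(2)}$ are the components of the force. Together with \eqref{W} and \eqref{q}, this is a semilinear system in one space dimension. Integration along characteristics bounds $W$ and $\ddot X$ uniformly on $[0,T]$.

Let $M(t)=\sup|\partial_2W|$. The differential equations along particles give
\[
|\partial_2q|+|\partial_2\dot X|\le C\Bigl(|\vartheta'(y_2)|+\int_0^tM\Bigr).
\]
Light rays cross the particles with relative speed at least $\frac12$. Hence $M(t)\le C(1+\|\vartheta'\|_{L^1}+\int_0^tM)$, so $M\le C$. We now fix $K$ so that the first condition of admissibility holds with $K-3$ for all small $\psi$. Higher derivatives satisfy linear equations with bounded principal coefficients, and so $\langle X\rangle_m\le\psi^{-C_m}$.

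The same equations give
\[
\partial_2q=\vartheta'(\mathbf e+O(\epsilon))+O(\epsilon),\qquad|\partial_2\dot X|\lesssim\epsilon(1+|\vartheta'|).
\]
The only nonzero entry of $\Pi$ is therefore
\[
\Pi_{22}=\partial_2f_{(2)}=-\vartheta'(1+o(1))+O(1)\le C.
\]
We may take $\kappa_1=C$ and $\kappa_2=C\psi^{-2}\epsilon^{-2}$. The integral \eqref{cost} is then $O(\epsilon\psi^{-2})$.

Take $\tau_0=\psi e_2$ and $\sigma=\varpi\partial_1$. Then $D_\sigma Q=O(1)$. At $t=0$ we have $\epsilon^2D_\tau Q=\varpi^2\psi^{-1}\mathbf e$, so \eqref{slow} gives $\sg(\tau)=\varpi^2\psi^{-1}e_2+O(\psi^{20})$. The vector $\tau-\tau_0$ is parallel to $\partial_1$. The $\partial_1$ component of \eqref{tau} gives
\[
\tau=\psi e_2-\tfrac12s^2\sigma+O(\psi^{20})\qquad\text{in }C^2.
\]
This is the first model in \eqref{models}. Hence the solution is in position $\psi$.

\subsection{The iteration}\label{sec:iteration}
Let $X_{-1}$ be this solution for a small value $\psi_0$. Put $\psi_{n+1}=\psi_n^{1.01}$. The corresponding numbers $\Lambda_n$ satisfy $\Lambda_n=\Lambda_0^{(1.01)^{n/2}}$. Define
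\[
\log\lambda_i=\Lambda_0^{\frac12(1.01)^{i/4}},\qquad i\ge-1.
\]
The ratios $\log\lambda_i/\log\lambda_{i-1}$ tend to infinity with $i$, and they are all large if $\psi_0$ is small. We apply Proposition \ref{round} repeatedly. The $n$-th application uses the frequencies $\lambda_{2n}$ and $\lambda_{2n+1}$, and produces the solutions $X_{2n}$ and $X_{2n+1}$. Their final times $T_i$ decrease to a limit $T_\infty\ge\psi_0^{50}$.

We check the assumptions by induction. By Proposition \ref{wave}\,\textbf{iii}, there is a constant $C$ such that $\langle X_{i-1}\rangle_{m_0}\le\lambda_{i-1}^C$ implies $\langle X_i\rangle_{m_0}\le\lambda_i^C$. The bound holds for $X_{-1}$ if $\psi_0$ is small. The other quantities that $R$ must bound are at most a power of $\psi_n^{-1}\langle X_{i-1}\rangle_{m_0}$. So for the $i$-th wave we may take $R=\lambda_{i-1}^{C'}$. Then $\lambda_i\ge R^{C_0}$ and \eqref{sizes} hold, and $c\Lambda_n\ge C_0\log\lambda_i$. Since $\sum\psi_n^{1/5}$ is small, all the solutions are admissible with constants $(K-2,\delta_0/4)$.

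Now fix any $m'$. Proposition \ref{wave}\,\textbf{iii} gives
\[
\log\langle X_i\rangle_{m'}\le C_{m'}\bigl(\log\lambda_i+\log\langle X_{i-1}\rangle_{m'}\bigr).
\]
Because $\log\lambda_i$ grows faster than any geometric sequence, it follows that $\log\langle X_i\rangle_{m'}=O(\log\lambda_i)$. Thus, for every $m$, the assumptions of Proposition \ref{wave}\,\textbf{iv} hold for all large $i$. The initial velocities $\dot X_i(0)$ therefore converge in $C^\infty$ to a divergence free field $v_0$. For one given $m$, these assumptions hold for all $i\ge0$ if $\psi_0$ is small, and then $\|v_0\|_{H^m}\le\sum\lambda_i^{-1/2}$.

Let $T_*$ be the lifespan of the smooth solution with data $(v_0,Q_0,W_0)$. Suppose that $T_*>T_\infty$. By continuous dependence, the charge gradients of $X_i$ would be bounded on $[0,T_i]$ uniformly for large $i$. But (P1) and (P2) show that they exceed $c\psi_n^{-101}$ for $i=2n-1$. Hence $T_*\le T_\infty$. On compact subintervals of $[0,T_*)$ the solution is the limit of the $X_i$. So $v$, $Q$, $W$ and $\nabla W$ are bounded on $[0,T_*)$.

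With these bounds, the vorticity satisfies $|\dot\omega|\le C(1+|DQ|)$. The $H^3$ norm $\mathcal H$ of $(v,Q,W)$ satisfies
\[
\dot{\mathcal H}\le C\bigl(1+\|\nabla v\|_\infty+\|DQ\|_\infty\bigr)(1+\mathcal H).
\]
If $\|DQ\|_\infty$ were integrable on $[0,T_*)$, then $\omega$ would be bounded. The inequality $\|\nabla v\|_\infty\le C(1+\|\omega\|_\infty)\log(e+\|v\|_{H^3})$ of \cite{BKM} would bound $\mathcal H$, and the solution would continue. If $\|\nabla v\|_\infty$ were integrable, then \eqref{slow} would bound $DQ$. So neither is integrable. Both quantities are gauge invariant, and we arrive at our main result.

\begin{theorem}\label{main}
Let $G$ be a compact Lie group and let $\Gamma$ be a smooth curve in $\mathfrak g$ with $\Gamma'(0)\ne0$. For every $m\in\mathbb N$ and $\delta>0$ there are smooth initial data for \eqref{EYM} on $\mathbb T^2$, satisfying the Gauss law, such that:
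\begin{itemize}
\item[\bf i] $\|v_0\|_{H^m}<\delta$, and $Q_0$ takes its values in $\Gamma((-\delta,\delta))$;
\item[\bf ii] the maximal smooth solution has lifespan $T_*<\delta$;
\item[\bf iii] $v$, $Q$, $F$ and $DF$ are bounded on $[0,T_*)\times\mathbb T^2$, while
\[
\int_0^{T_*}\|\nabla v\|_{L^\infty}\,dt=\int_0^{T_*}\|DQ\|_{L^\infty}\,dt=\infty.
\]
\end{itemize}
One has $\mathbf N=0$ if $\Gamma$ lies in $[\mathfrak g,\mathfrak g]$ or if $\Gamma(s)=s\mathbf e$.
\end{theorem}

\subsection{The case of a single species}
By \eqref{q}, the charge of each particle stays in its adjoint orbit. Any invariant set of charges is therefore preserved by the evolution.

\begin{theorem}\label{dichotomy}
Let $G$ be compact and connected, and let $\mathcal S$ be a nonempty connected $\operatorname{Ad}$-invariant submanifold of $\mathfrak g$, for example an adjoint orbit. The following are equivalent:
\begin{itemize}
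\item[\bf i] Every smooth initial datum for \eqref{EYM} on $\mathbb T^2$ with charge in $\mathcal S$ has a global smooth solution.
\item[\bf ii] $\mathcal S$ consists of one central element.
\end{itemize}
\end{theorem}
\pf If $\mathcal S$ is not a point, it contains a regular curve, and Theorem \ref{main} shows that \textbf{i} fails. If $\mathcal S$ is a point, that point is central, and the Gauss law gives $Q\equiv\mathbf N$.

In that case the components of $A$ orthogonal to $\mathbf N$ solve the source-free Yang-Mills equations and do not act on the fluid. \cite{GV} prove that in two space dimensions these equations have global solutions in the temporal gauge, for data in local Sobolev spaces satisfying the Gauss constraint. This covers smooth periodic data.

It remains to treat the Maxwell field along $\mathbf N$. Put $\mathsf b=\gamma(\mathbf N,F_{12})$. The equations give
\[
(\partial_t+v\cdot\nabla)(\omega+\mathsf b)=0,\qquad(\partial_t^2-\partial_1^2-\partial_2^2)\,\mathsf b=|\mathbf N|^2\omega.
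\]
So $\omega+\mathsf b$ is bounded. The planar wave kernel is positive and has mass $t$. By Gronwall's inequality, $\mathsf b$ and $\omega$ are bounded on bounded time intervals. Conservation of energy bounds $v$ in $L^2$, and hence in $L^\infty$. The logarithmic inequality used above now closes the $H^3$ estimate for $v$ and the Maxwell field.\epf

Solutions on $\mathbb T^2$ are also solutions on $\mathbb T^d$, so Theorem \ref{main} holds on flat square tori of every dimension $d\ge2$. Our argument does not address the stability of the singularity or the compressible equations.

\end{document}
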